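# The amortized complexity of dynamic edge orientation is $2^{\Theta(\log^* n)}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** How many edge flips per update are needed to maintain a constant out-degree orientation of a fully dynamic forest? The question goes back to Brodal and Fagerberg (1999), and no lower bound has excluded a constant. We prove that $\Omega(2^{\log^* n})$ amortized flips are necessary, even offline. We also prove that $2^{O(\log^* n)}$ deterministic amortized time suffices. In graphs of arboricity $\alpha$, the upper bound gives out-degree $(2+\varepsilon)\alpha$, or fractional out-degree $(1+\varepsilon)\alpha$, in time independent of $\alpha$.

## 1. Introduction

A simple graph on $n$ vertices starts empty and undergoes edge insertions and deletions. A *fractional orientation* divides each edge's unit of load between its endpoints. It is a *fractional $\Delta$-orientation* if every vertex has load at most $\Delta$. When all shares are 0 or 1, this is an orientation with out-degree at most $\Delta$. The *recourse* is the total load moved across edges, which in the integral case is the number of flips.

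The *density* of a graph is $\max_{U\neq\emptyset}|E(U)|/|U|$. It is at most the arboricity. Logarithms are base 2.

### Previous results

For arboricity $\alpha$, the amortized bounds were as follows.

| Source | Out-degree | Flips per update |
|---|---|---|
| Brodal–Fagerberg [1] | $O(\alpha)$ | $O(\log n)$ |
| Kowalik [2] | $O(\alpha\log n)$ | $O(1)$ |
| He–Tang–Zeh [3] | $O(\beta\alpha)$ | $O(1+(\log n)/\beta)$ |
| De Man–Dhulipala–Gowda–Wang [4] | $(2+\varepsilon)\alpha$, or $(1+\varepsilon)\alpha$ fractionally | $O(\log n)$ |
| Hiken–Wein [5] | $O(\alpha)$ | $O(\alpha\log\log n)$ |
| Preprint [6] | $O(\alpha)$ | $O(\log\log n)$ |

Our starting point is [4], which uses fractional orientations to maintain core numbers and densest subgraphs with logarithmic work. We ask what maintaining such an orientation inherently costs.

A further preprint [7] announces iterated-logarithmic update time. Its full text was not available to us, so we do not quote its exact bound, and our upper bound may overlap with it. Both [5] and [7] state that no known lower bound rules out constant out-degree with constant update time.

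### Results

**Theorem 1.** There is an absolute constant $c>0$ with the following property. For all integers $\alpha\ge1$ and $n\ge2\alpha$, and all $\Delta\ge\alpha$, there is an update sequence on $n$ vertices, of arboricity at most $\alpha$ throughout, on which every sequence of fractional $\Delta$-orientations has amortized recourse at least
$$c\cdot2^{\log^*(n/\alpha)-\log^*(\Delta/\alpha)}-1 .$$

The sequence is fixed in advance and ends with the empty graph, so it can be repeated. The bound therefore applies to randomized and offline algorithms.

**Theorem 2.** Fix $0<\varepsilon\le1$ and an integer $b\ge1$. Suppose the density never exceeds a given $\alpha\ge1$. A deterministic algorithm maintains a fractional $(1+1/b)(1+\varepsilon)\alpha$-orientation, with shares that are multiples of $1/b$, in $2^{O(\log^* n)}$ amortized time and recourse. The implied constant depends only on $\varepsilon$ and $b$.

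A deletion is given a pointer to its edge. Otherwise, locating the edge adds $O(b\alpha)$ time. For $b=1$ the algorithm is that of Brodal and Fagerberg.

The theorems have the following consequences.

- For every constant $\Delta\ge2$, the optimal amortized cost of a $\Delta$-orientation of a dynamic forest is $2^{\Theta(\log^* n)}$. For $\alpha\le\sqrt n$, the same holds for out-degree $C\alpha$ with any constant $C>2$, and fractionally with any constant $C>1$.
- Constant, inverse-Ackermann and even $(\log^* n)^{O(1)}$ recourse are impossible in these regimes. Theorem 2 can be improved only in the constant in the exponent.
- No algorithm for fully dynamic load balancing has both constant competitive ratio and constant amortized reassignments. This holds even for unit jobs with two permitted machines each: view jobs as edges and machines as vertices.
- A maximal matching can be maintained deterministically in $O(\alpha)+2^{O(\log^* n)}$ amortized time. This uses the reduction of Neiman and Solomon [8], which turns a $\Delta$-orientation with update time $T$ into a maximal matching with update time $O(\Delta+T)$.

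### Methods

The lower bound iterates a construction that doubles the number of forced flips per edge and exponentiates the size. The underlying graph operation is a variant of the $\mathbb Z_2$-homology cover, iterated for a different purpose in [9]. Our probes are related to the flipping game of Kaplan and Solomon [10].

The upper bound rests on a smoothing theorem for interleaved sequences. Its proof combines a reduction from $N$ positions to $\log N$ positions, in the spirit of Cole and Vishkin [11], with heavy paths and ladders [12, 13]. Splitting edges into tokens is as in [14]. Both proofs are self-contained.

## 2. The lower bound

Let $H=(V,E)$ be a simple graph. A *$q$-schedule* for $H$ is a sequence of edge insertions, edge deletions and vertex *probes* with these properties.

1. Each edge is inserted once and later deleted once. The edges present at any moment form a forest.
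2. Each vertex is probed exactly $q$ times.
3. The lifetime of each edge $uv$ contains $q$ disjoint time intervals, each of which has a probe of $u$ at one end and a probe of $v$ at the other.

Probes are used only in the analysis.

**Lemma 3.** On a $q$-schedule, every sequence of fractional $\Delta$-orientations has recourse at least $q(|E|-\Delta|V|)$.

*Proof.* Take one of the $q$ intervals of an edge $uv$. Add the share of $u$ at the probe of $u$, the share of $v$ at the probe of $v$, and the load moved across $uv$ in between. The sum is at least 1. Now sum over all $q|E|$ intervals. The shares counted at any one probe total at most $\Delta$, and there are $q|V|$ probes. ∎

**Lemma 4 (doubling).** If $H$ has $m$ edges and a $q$-schedule, then some simple graph with $2^m|V|$ vertices and $2^mm$ edges has a $(2q+1)$-schedule.

*Proof.* Number the edges in order of deletion, and write the schedule as
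$$B_1,\ \mathrm{delete}(e_1),\ B_2,\ \mathrm{delete}(e_2),\ \dots,\ B_m,\ \mathrm{delete}(e_m),\ B_{m+1},$$
where each $B_i$ consists of insertions and probes.

The new graph $H'$ has vertex set $V\times\{0,1\}^m$. For each edge $e_j=uv$, with a fixed order of its endpoints, and each $z\in\{0,1\}^m$, an edge $(e_j,z)$ joins $(u,z)$ to $(v,z\oplus\mathbf 1_j)$. Here $z\oplus\mathbf 1_j$ is $z$ with bit $j$ changed. Distinct edges at a vertex of $H'$ project to distinct edges of $H$.

For a binary string $x$ of length $i-1\le m$, define $\mathrm{Visit}(x)$ as follows.

- Run through $B_i$. For each insertion of $e$, insert all $(e,z)$ with $z$ extending $x$. For each probe of $v$, probe all $(v,z)$ with $z$ extending $x$.
- If $i\le m$, call $\mathrm{Visit}(x0)$ and then $\mathrm{Visit}(x1)$. Otherwise, probe $(v,x)$ once for every $v$.
- Repeat the first step in reverse order, replacing insertions by deletions.

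The new schedule is the visit of the empty string. Each edge is inserted and deleted once, and each vertex is probed $2q+1$ times.

*Property 3.* Suppose $e_j$ is inserted in $B_i$, so $i\le j$. The probes during its lifetime lie in $B_i,\dots,B_j$. The two endpoints of $(e_j,z)$ agree in their first $j-1$ bits. Hence the $q$ intervals of $e_j$ are reproduced on the way down the recursion to this common prefix, and again on the way up. In between, each endpoint is probed at its own leaf, which gives one more interval. All of this happens while $(e_j,z)$ is present.

*The forest property.* Fix a moment, and let $t\in\{0,1\}^m$ extend the argument of the innermost active call. Then:

$(*)$ If $(e,z)$ is present and $e$ is inserted in $B_i$, then $z$ and $t$ agree in their first $i-1$ bits.

Suppose the present edges contain a cycle. Let $j$ be the least index such that the cycle uses a copy of $e_j$. The copies of $e_j$ are exactly the edges that change bit $j$. So the cycle has a segment that starts and ends with distinct copies of $e_j$, and whose internal vertices all differ from $t$ in bit $j$.

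Every other edge of this segment is a copy of some $e_l$ with $l>j$. By $(*)$, $e_l$ is inserted in some $B_i$ with $i\le j$. Thus, in the old schedule, all edges in the projection of the segment are present just before $e_j$ is deleted.

The projection is therefore a non-backtracking walk in a forest. Such a walk is a path, but this one uses $e_j$ twice, a contradiction. ∎

*Proof of Theorem 1.* First let $\alpha=1$, and put $d=\lceil2\Delta\rceil$. The complete graph $K_{2d+1}$ has a 0-schedule: insert each edge and immediately delete it.

Apply Lemma 4 a total of $k$ times. This gives a $(2^k-1)$-schedule for a graph with $m_k$ edges and $m_k/d$ vertices. It has $2m_k$ updates and, by Lemma 3, recourse at least $(2^k-1)m_k/2$.

Since $2m_{k+1}\le2^{2m_k}$, we have $\log^*(2m_k)\le k+\log^*\Delta+O(1)$. So the graph fits on $n$ vertices for $k=\log^*n-\log^*\Delta-O(1)$. If this $k$ is negative, the claim is trivial for small enough $c$.

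For general $\alpha$, take the forest sequence for $\lfloor n/\alpha\rfloor$ vertices and load $\Delta/\alpha$. Replace each vertex by $\alpha$ vertices and each edge by $K_{\alpha,\alpha}$. Rooting the forest gives an acyclic orientation of out-degree at most $\alpha$, so the arboricity is at most $\alpha$. Averaging the shares over each $K_{\alpha,\alpha}$ turns a fractional $\Delta$-orientation into a fractional $(\Delta/\alpha)$-orientation of the forest. This divides the number of updates by $\alpha^2$ and the recourse by at least $\alpha^2$. ∎

## 3. The algorithm

For a nonnegative vector $y$, write $y(J)=\sum_{t\in J}y(t)$, and write $\|y\|$ for its total mass. Section 4 proves the following theorem.

**Theorem 5 (smoothing).** Let $N\ge2$ and $0<\eta\le1/2$. There are a number
$$R=2^{O(\eta^{-1}\log(1/\eta)\,\log^*N)}$$
and a map $S:\mathbb R_{\ge0}^N\to\mathbb R_{\ge0}^N$ with these properties.

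**(a)** $\|Sy\|\le(1+\eta)\|y\|$ for every $y$.

**(b)** Let $\xi\in[0,1]^N$ be supported in an interval $I$. Suppose $\xi(J)\le\min\{y(J),y'(J)\}+1$ for every interval $J$. Then
$$\sum_{t\in I}\min\{Sy(t),Sy'(t)\}\ \ge\ (1-\eta)\|\xi\|-R .$$

So if two vectors interleave, their images overlap pointwise, although each image is computed without knowing the other vector.

*Proof of Theorem 2.* Let $\Delta=(1+1/b)(1+\varepsilon)\alpha$. Each edge has $b$ tokens of weight $1/b$, initially placed at one endpoint. While some vertex has load greater than $\Delta$, it *fires*: it passes one token across each incident edge on which it holds a token.

Each vertex keeps a linked list of the edges on which it holds a token. The running time is then linear in the number of updates and token moves.

Put $N=n^3$ and $\eta=\varepsilon/8$, and take $S$ and $R$ from Theorem 5. Consider $N'\le N$ consecutive firings, numbered from 1. Suppose they make $f$ token moves on $h$ distinct edges, where each insertion counts as a new edge. We claim that
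$$f\le R'h,\qquad\text{where }R'=O(bR/\varepsilon)=2^{O(\log^*n)}.\tag{1}$$

*A lower bound on $f$.* The loads of the firing vertices, just before they fire, sum to at least $\Delta N'$. On an edge $uv$, pair each move that takes $v$ from $x$ tokens to $x-1$ with a move that takes it from $x-1$ to $x$. The pair contributes $x/b+(b-x+1)/b=1+1/b$ to this sum. At most one move per value of $x$ is unpaired, and it contributes at most 1. Hence $\Delta N'\le(1+1/b)f/2+bh$, which gives
$$2(1+\varepsilon)\alpha N'\le f+2bh.\tag{2}$$

*An upper bound on $f$.* Let $y_v(t)=1/b$ if firing $t$ is at $v$, and 0 otherwise. For an edge $e=uv$, let $\xi_e(t)=1/(2b)$ if firing $t$ moves a token of $e$, and 0 otherwise.

In any interval, the numbers of moves in the two directions of $e$ differ by at most $b$. So (b) applies to $\xi_e,y_u,y_v$, with $I$ the set of firings at which $e$ is present.

A graph of density at most $\alpha$ satisfies, for all nonnegative vertex weights $w$,
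$$\sum_{uv\in E}\min\{w_u,w_v\}=\int_0^\infty|E(\{v:w_v>\theta\})|\,d\theta\le\alpha\sum_vw_v .$$
Apply this to the graph at firing $t$, with $w_v=Sy_v(t)$, and sum over $t$. By (a) and (b),
$$(1-\eta)\frac f{2b}-Rh\le(1+\eta)\frac{\alpha N'}b.\tag{3}$$
Since $1-\eta-\frac{1+\eta}{1+\varepsilon}\ge\varepsilon/4$, inequalities (2) and (3) give (1).

*Summing over the execution.* By adding isolated vertices, assume $n\ge2R'$. Divide any finite prefix of the execution into groups of $n^3$ firings.

A full group during which $U$ edges are inserted satisfies $n^3\le f\le R'(n^2+U)$, and hence $f\le2R'U$. If there are $T$ insertions in all, the final partial group satisfies $f\le R'T$. So there are at most $3R'T$ moves in total. This also proves termination. ∎

## 4. Proof of the smoothing theorem

Here is the idea. If a vector has large mass in both halves of a dyadic interval, we deposit some of that mass at the midpoint. Two interleaved vectors then deposit at the same places.

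This misses mass that hangs in small pieces off a long path of the dyadic tree. Such a path is a new line with only $\log N$ positions, so we recurse on it.

The difficulty is that $y$ may be much denser than $\xi$, so the paths natural for $y$ need not be those natural for $\xi$. Sections 4.2–4.4 construct a family of paths that depends only on $y$, costs little, and covers every other path in few pieces, in a weighted sense.

**Parameters.** Let $\gamma\le1/100$ be a sufficiently small absolute constant times $\eta$. Put
$$k=\log^*N,\qquad \tau=k/\gamma,\qquad A=3/\gamma,\qquad \Lambda=\lceil\tau\log A\rceil .$$
Note that $k\log A\le\gamma\Lambda$ and $\Lambda\ge8\tau\ge800k$. A threshold $\sigma$ ranges over the $\Lambda$ values $2^{\Lambda+1},2^{\Lambda+2},\dots,2^{2\Lambda}$. All implied constants in this section are absolute.

### 4.1 Strands and deposits

Let $n_k=1$ and $n_j=2^{n_{j+1}}$, so that $n_0\ge N$. Pad all vectors with zeros to length $n_0$.

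The *level-$j$ tree* is the complete binary tree of dyadic intervals $(l,r]\subseteq(0,n_j]$, with unit intervals as leaves. For $j<k$, its node heights run from 0 to $n_{j+1}$. A *vertical path* is a sequence of nodes in which each is followed by its parent.

A *strand* of level $j$ is a sequence of formal *points* $L=(p_a)_{a\in W}$, indexed by an integer interval $W\subseteq[0,n_j]$. Strands are defined recursively.

- At level 0, $W$ is any interval and $p_a=a$.
- Let $L$ have level $j<k$. Choose a side $s\in\{\text{left},\text{right}\}$ and a vertical path $(x_h)$ in the level-$j$ tree, indexed by height. Require the $s$-endpoint $s(x_h)$ of every node on the path to lie in $W$. The sequence whose point of index $h$ is the triple $(p_{s(x_h)},x_h,s)$ is a strand of level $j+1$, called a *child* of $L$.

The *parent* of the point $(p,x,s)$ is $p$. The *time* of a point is its level-0 ancestor. The parent map is monotone along a child, so times are monotone along every strand.

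A *substrand* consists of consecutive points. To *split* a strand is to partition its points into substrands. If $L'$ is a substrand of $L$, then every child of $L'$ is a child of $L$. Conversely, the points of a child of $L$ whose parents lie in $L'$ form a child of $L'$. Empty strands are always ignored.

If $p_{a-1}$ and $p_a$ have times $t_1\le t_2$, in either order, then *cell $a$* of $L$ is $(t_1,t_2]$. Given $y$, its *mass* is $\min\{\tau,y((t_1,t_2])\}$. Let $m_L(x)$ be the total mass of the cells of $L$ with index in the node $x$. Let $m(L)$ be the total mass of all cells of $L$.

In a child of $L$, consider the cell between the points of $x_h$ and $x_{h+1}$. If the sibling $x'$ of $x_h$ lies on side $s$, this cell is the union of the cells of $L$ in $x'$, and it has mass
$$\min\{\tau,m_L(x')\}.\tag{4}$$
Otherwise the cell is empty. In particular, the mass of a child is at most the mass of its top node.

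Define
$$g(a,b)=(a+b-\sigma)^+-(a-\sigma)^+-(b-\sigma)^+=\min\{a,\,b,\,\sigma,\,(a+b-\sigma)^+\}.$$
This function is nondecreasing and 1-Lipschitz in each variable. For a node $x$ with children $x',x''$, let $d_L(x)=g(m_L(x'),m_L(x''))$. Leaves have mass at most $\tau\le\sigma$, so the sum over internal nodes telescopes:
$$\sum_xd_L(x)=(m(L)-\sigma)^+.\tag{5}$$

If $d_L(x)>0$, then the midpoint of $x$ lies in $W$. The *deposit* $D_L$ is the vector on points that puts $(d_L(x)-\tau)^+$ on the point of $L$ indexed by this midpoint. If $L'$ is a substrand of $L$, then $D_{L'}\le D_L$.

If $L$ is split into $L_1,\dots,L_K$, then
$$\Big\|D_L-\sum_iD_{L_i}\Big\|\le2K\sigma.\tag{6}$$
Indeed, at each node at most one $d_{L_i}$ is nonzero, and it is at most $d_L$. The split loses $K-1$ cells. So by (5), the left side is at most
$$(m(L)-\sigma)^+-\sum_i(m(L_i)-\sigma)^+\le(K-1)\tau+K\sigma .$$

### 4.2 Basic strands

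Fix $y$. The *rank* of a node $x$ in $L$ is $\lfloor\log m_L(x)\rfloor$ if $m_L(x)\ge2$, and 0 otherwise.

The nodes of a given rank $\rho>0$ form disjoint vertical paths, called *rank paths*. Their top nodes are disjoint intervals, so there are at most $m(L)/2^\rho$ of them. For a rank path $Q$ and a side $s$, let $L[Q,s]$ be the child formed by the nodes of $Q$ whose $s$-endpoint lies in $W$.

The *basic* strands are the full level-0 strand and, recursively, all $T[Q,s]$ with $T$ basic. By induction, they have no points in common. Put $D_*=\sum_{T\text{ basic}}D_T$.

**Lemma 6.** We have $\|D_*\|\le\|y\|$. At each level, the basic strands satisfy $\sum_T(m(T)-\sigma)^+\le\|y\|$.

*Proof.* Both statements follow by summing the inequality
$$\|D_T\|+\sum_{Q,s}\big(m(T[Q,s])-\sigma\big)^+\le(m(T)-\sigma)^+$$
over basic strands $T$.

To prove it, let $Q=(x_0,\dots,x_r)$ be a rank path of $T$. Let $c_i$ be the minimum of $\tau$ and the mass of the sibling of $x_{i-1}$. Put $C_i=c_1+\dots+c_i$, so that $C_i\le m_T(x_i)$. By (4), the two strands $T[Q,s]$ have total mass at most $C_r$. Hence
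$$\sum_s\big(m(T[Q,s])-\sigma\big)^+\le(C_r-\sigma)^+=\sum_{i=1}^rg(C_{i-1},c_i)\le\sum_{i=1}^r\min\{\tau,d_T(x_i)\}.$$
Sum over $Q$, add $\|D_T\|$, and use (5). ∎

We now give each point $p$ a rank $\rho(p)$.

- At level 0, it is $\lceil\log(\tau n_0)\rceil$.
- If $p$ lies in a basic strand $T[Q,s]$, it is the rank of $Q$.
- If $p$ lies in no basic strand, it is 0.

Thus, if $p$ lies in the basic strand $T$, the rank of $(p,x,s)$ is the rank of $x$ in $T$. A basic strand whose points have rank $\rho$ has mass less than $2^{\rho+1}$. So a point's rank is at most its parent's rank.

For a point $p$ of level $j$, let $\rho_i(p)$ be the rank of its level-$i$ ancestor. The nonincreasing sequence $(\rho_0(p),\dots,\rho_j(p))$ is its *signature*.

A strand is *$i$-uniform* if its points agree in $\rho_0,\dots,\rho_i$. A level-$j$ strand is *plain* if it is $j$-uniform. Basic strands are plain.

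**Lemma 7.** Let $L$ be an $i$-uniform strand of level $j$.

1. If $i<j$, then $\rho_{i+1}$ is monotone along $L$.
2. If $i=j$, then either $\rho_j>0$ and $L$ is a substrand of a basic strand, or $\rho_j=0$ and $m(L)<2$. In both cases $D_L\le D_*$.

*Proof.* Take strands $L_0,\dots,L_j=L$, each a child of the previous one. Shorten $L_{j-1},\dots,L_0$ in turn, so that their end points are ancestors of the end points of $L$.

We show by induction on $l\le i$ that either $\rho_l>0$ and $L_l$ lies in a basic strand, or $\rho_l=0$ and $m(L_l)<2$. This holds for $l=0$, and the second alternative passes from $l$ to $l+1$.

Suppose $l<i$ and $L_l$ lies in a basic strand $T$. The two end nodes of $L_{l+1}$ have the same rank $\rho_{l+1}$ in $T$, so all its nodes do. If this rank is positive, the nodes lie on one rank path. If it is zero, then $m(L_{l+1})<2$. This completes the induction and proves part 2.

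For part 1, if $\rho_i=0$ then $\rho_{i+1}=0$ throughout. Otherwise $L_{i+1}$ is a child of a basic strand, and ranks are monotone along a vertical path. ∎

By part 1, a strand $L$ with $K$ distinct signatures splits into $K$ plain strands. Part 2 and (6) then give
$$\|(D_L-D_*)^+\|\le2K\sigma.\tag{7}$$

### 4.3 Admissible states

Partition the ranks into consecutive intervals called *zones*, numbered $0,1,2,\dots$ in increasing order.

- Each rank below $8\Lambda$ forms its own *narrow* zone.
- The remaining zones are *wide*. The wide zone starting at rank $r$ contains $\lfloor2^{r/(8k)}\rfloor$ ranks.

Only $O(\Lambda)$ zones contain ranks of points. To see this, put $u=r/(8k)$. At most $1+8k/2^t$ wide zones start with $u\in[t,t+1)$. So $O(k)$ wide zones start with $u\le2\log(16k)$. Beyond that, each zone takes $u$ to at least $2^{u/2}$. The largest rank is therefore reached after $O(\log^*(\tau n_0))=O(\Lambda)$ further zones.

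A *state* is a triple $(L,i,z)$, where $L$ is an $i$-uniform strand of level $j\ge i$ and $z$ is a zone, subject to the following.

- If $i=j$, then $\rho_j$ lies in zone $z$. The state is called *plain*.
- If $i<j$, then all values of $\rho_{i+1}$ on $L$ lie in zone $z$. The state is called *mixed*. The level sets of $\rho_{i+1}$ are substrands by Lemma 7, and we call them its *blocks*.

The *weight* of the state is $A^{2k-i-j}\,2^{\gamma z}$, which is at least 1.

All plain states are *admissible*. The admissible mixed states are generated by three rules.

**Seed.** Take a basic strand $T$ of level $i<k$, a rank path $Q$ of $T$ with rank in a wide zone $z$, and a side $s$. Form the child $L$ from the nodes of $Q$ and their ancestors with rank in $z$, keeping those whose $s$-endpoint is an index of $T$. Then $(L,i,z)$ is admissible.

**Advance.** Take an admissible mixed state $(L,i,z)$ of level less than $k$, one of its blocks, and a side $s$.

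- If $s$ is right, start at the leaf whose right endpoint is the first index of the block.
- If $s$ is left, start at the leaf whose left endpoint is the last index of the block.

If that leaf exists, form the child $L'$ from it and all its ancestors whose $s$-endpoint is an index of $L$. Then $(L',i,z)$ is admissible.

**Descend.** Take an admissible mixed state $(L,i,z)$ of level greater than $i+1$, one of its blocks, and a zone $z'\le z$. Let $L'$ consist of the points of the block with $\rho_{i+2}$ in zone $z'$. Then $(L',i+1,z')$ is admissible.

Let $\varphi_y(L)$ be the least weight of an admissible state whose strand has $L$ as a substrand, or $\infty$ if there is none. Neither admissibility nor $\varphi_y$ depends on $\sigma$.

**Lemma 8 (splitting).** Every child $C$ of a strand $L$ can be split into substrands $C_1,C_2,\dots$ with $\sum_l\varphi_y(C_l)\le\varphi_y(L)$.

*Proof.* It suffices to take an admissible state $(L,i,z)$, of level $j$ and weight $\omega$, and split $C$ with total weight at most $\omega$. We use induction on $j-i$. Put $\kappa=\sum_{t\ge0}2^{-\gamma t}\le2/\gamma$, so that $1+\kappa\le A$.

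*Case $i=j$.* Split $C$ according to the zone $z'\le z$ of $\rho_{j+1}$. A part in a narrow zone is plain.

If there is a part in a wide zone, then $L$ lies in a basic strand by Lemma 7. That part lies in the seed of the rank path containing its lowest node.

Each part therefore has weight at most $(\omega/A)2^{-\gamma(z-z')}$. The total is at most $\kappa\omega/A$.

*Case $i<j$.* Assume $C$ uses right endpoints; the other side is symmetric. Let $X$ be the block containing the parent of the lowest point of $C$. Split $C$ into $C'$, the points with parents in $X$, and the rest, $C''$.

If $C''$ is nonempty, let $a$ be the first index of the block after $X$. Each node of $C''$ has right endpoint at least $a$. It also contains the lowest node of $C$, whose right endpoint is less than $a$. So it contains the leaf $(a-1,a]$. Thus $C''$ lies in an advance, of weight $\omega/A$.

The strand $C'$ is a child of $X$. If $i+1=j$, then $X$ is the strand of a plain state of weight $\omega/A$, and induction applies.

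Otherwise, the descend rule splits $X$ into admissible states of total weight at most $\kappa\omega/A$. Split $C'$ according to which of these states contains the parent of each point, and apply induction to each part.

The total weight is at most $(1+\kappa)\omega/A\le\omega$. ∎

### 4.4 The map, and the proof of (a)

Let $S_\sigma y$ be the pointwise maximum of $D_L$ over all admissible states $(L,i,z)$. For $1\le t\le N$, define
$$Sy(t)=\frac1\Lambda\sum_\sigma\ \sum_{p\text{ of time }t}S_\sigma y(p).$$
By Lemmas 6 and 7,
$$\|S_\sigma y\|\le\|y\|+\sum_{\text{admissible mixed }(L,i,z)}\|(D_L-D_*)^+\|.\tag{8}$$

Fix a seed whose zone is $[r,r+w)$. A state generated from it is reached by at most $k$ advances and at most $k$ descents.

- Apart from the choice of zones, each step has at most $3w$ options. This gives at most $(4w)^{2k}$ sequences of options.
- The chosen zones form a nonincreasing sequence of integers in $[0,r]$. This gives at most $\binom{r+k}k$ further choices.
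- Each resulting strand has at most $\binom{r+w-1+k}{k}\le w^k\binom{r+k}k$ signatures.

Summed over all states generated from the seed, the number of signatures is therefore at most
$$16^kw^{3k}\binom{r+k}k^2\le2^{3r/8}\big(4e(1+r/k)\big)^{2k}\le2^{r/2},$$
where the last step uses $r/k\ge200$. By (7), a seed whose rank path has rank $\rho\ge r$ contributes at most $2\sigma2^{\rho/2}$ to (8).

A basic strand $T$ with a node of rank $\rho\ge8\Lambda$ has $m(T)\le2(m(T)-\sigma)^+$. By Lemma 6, there are at most $4k\|y\|/2^\rho$ seeds of rank $\rho$. So the sum in (8) is at most
$$8k\sigma\|y\|\sum_{\rho\ge8\Lambda}2^{-\rho/2}\le28k\,2^{-2\Lambda}\|y\|\le\gamma\|y\|.$$
This proves (a).

### 4.5 Proof of (b)

Put $\varphi=\varphi_y\varphi_{y'}$. Each factor can only decrease on passing to a substrand. So, by taking common refinements, Lemma 8 also holds for $\varphi$.

Let $\Phi$ be the value of $\varphi$ on the full level-0 strand. Since $O(\Lambda)$ zones are used,
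$$\log\Phi\le4k\log A+O(\gamma\Lambda)=O(\gamma\Lambda).$$
For $\gamma$ small enough, $\Phi\le2^{\Lambda/2}$.

**Masses for $\xi$.** Put $\lambda=\tau/(\tau+1)$ and $\tau'=\lambda\tau\ge\tau-1$. Give each cell $J$ the *$\mu$-mass* $\lambda\min\{\tau,\xi(J)\}$. Define $\mu_L(x)$, $M(L)$ and $e_L(x)$ from these masses, just as $m_L(x)$, $m(L)$ and $d_L(x)$ were defined. Identity (4) holds with $\tau'$ in place of $\tau$, and (5) holds unchanged.

For both $y$ and $y'$ we have $\mu_L(x)\le m_L(x)+1$. To see this, suppose $c$ of the cells in $x$ have $y(J)\ge\tau$, so that $c\le m_L(x)/\tau$. The other cells form at most $c+1$ time intervals. By the hypothesis of (b),
$$\mu_L(x)/\lambda\le m_L(x)+c+1\le m_L(x)/\lambda+1.$$

Hence $d_L(x)\ge e_L(x)-2$ for both vectors. If $\varphi(L)<\infty$, the sum of $\min\{S_\sigma y,S_\sigma y'\}$ over the points of $L$ is therefore at least
$$G_\sigma(L):=\sum_x(e_L(x)-\tau-2)^+ .$$
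A point contributing to $G_\sigma(L)$ has positive $\xi$-mass on both sides, so its time lies in $I$.

**Runs.** We build a family of strands, called *runs*, that does not depend on $\sigma$.

Split the full level-0 strand into *root runs* of $\mu$-mass at most $2^{3\Lambda+1}$, where all but the last have $\mu$-mass at least $2^{3\Lambda}$. Each cut loses mass at most 1.

Given a run $L$ of level less than $k$, compute its ranks and rank paths using $\mu$-masses. For each rank path $Q$ of rank $\rho\ge\Lambda$ and each side $s$, split $L[Q,s]$ by Lemma 8 for $\varphi$. The parts $L'$ with $M(L')\ge1$ are runs, called the *successors* of $L$. Give each of them the label $P(L')=2^{\rho+1}$, which is at least $M(L')$.

Every run has $\varphi\le\Phi$, so each split has at most $\Phi$ parts. Distinct runs have no points in common. A minimum of sums is at least the sum of the minima, so
$$\sum_{t\in I}\min\{Sy(t),Sy'(t)\}\ge\frac1\Lambda\sum_\sigma\sum_{\text{runs }L}G_\sigma(L).\tag{9}$$

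**Lemma 9.** Let $L$ be a run, and put $\psi(L)=\varphi(L)M(L)^\gamma$. With sums taken over the successors $L'$ of $L$,

1. $\displaystyle\sum M(L')\le M(L)$;
2. $\displaystyle G_\sigma(L)\ge(M(L)-\sigma)^+-\sum_{P(L')>\sigma}M(L')-\frac{5M(L)}\tau$;
3. $\displaystyle\sum P(L')\psi(L')\le\frac{16}\gamma M(L)\psi(L)$.

*Proof.* Write $M=M(L)$. At level $k$ there are no successors and $M\le\tau$, so the claims are trivial. Assume the level is less than $k$.

*Part 1.* Call a node *big* if its $\mu$-mass is at least $2^\Lambda$. By (4), each nonempty cell of a successor comes from the sibling of a big node. Different cells come from siblings with different parents.

The siblings that are not big are pairwise disjoint, and they are disjoint from all minimal big nodes.

Each big sibling contributes at most $\tau\le2^\Lambda$, and its parent has two big children. There are at most as many such parents as minimal big nodes. So the mass of the minimal big nodes pays for these cells.

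*Part 2.* For $e\ge0$,
$$(e-\tau-2)^+\ge e-\min\{\tau',e\}-3e/\tau'.$$
By (5), it suffices to show that
$$\sum_x\min\{\tau',e_L(x)\}\le\sum_{P(L')>\sigma}M(L')+M/\tau .$$

A node with $e_L(x)>0$ has mass greater than $\sigma$. So it lies on a rank path $Q$ whose successors have label greater than $\sigma$. By (4), its term is at most the mass of the corresponding cell of $L[Q,\text{left}]$ or $L[Q,\text{right}]$.

There are at most three exceptions on $Q$: the bottom node and, on each side, the first node whose endpoint leaves the index interval of $L$.

On each side, splitting loses fewer than $\Phi$ cells, and the discarded parts have total mass less than $\Phi$. So the loss for $Q$ is at most $7\tau\Phi$.

There are at most $2M/2^\Lambda$ rank paths of rank at least $\Lambda$. The total loss is thus at most $14\tau M2^{-\Lambda/2}\le M/\tau$.

*Part 3.* There are at most $M/2^\rho$ paths of rank $\rho$, and each has two sides. By Lemma 8, the sum is at most
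$$2\varphi(L)\sum_{\rho\le\log M}\frac M{2^\rho}\,2^{(\rho+1)(1+\gamma)}\le\frac{16}\gamma\,\varphi(L)M^{1+\gamma}.\qquad∎$$

**Summing the gains.** Fix a root run $L_0$ of mass $M_0\ge1$. In the following sums, $L$ ranges over $L_0$ and its descendants, and $L'$ over its proper descendants.

By part 1 of Lemma 9, the runs at each level have total mass at most $M_0$. Sum part 2 over the runs, using $M(L')=(M(L')-\sigma)^++\min\{M(L'),\sigma\}$. This gives
$$\sum_LG_\sigma(L)\ge M_0-\sigma-O(\gamma)M_0-\sum_{L':\,P(L')>\sigma}\min\{M(L'),\sigma\}.\tag{10}$$

It remains to show that the last term is small on average over $\sigma$. Since $\sigma$ and $P(L')$ are powers of two,
$$\sum_{\sigma<P(L')}\min\{M(L'),\sigma\}\le M(L')\Big(2+\log\frac{P(L')}{M(L')}\Big).\tag{11}$$

For the successors $L'$ of a single run $L$, part 3 and the inequality $\log x\le x$ give
$$\sum M(L')\log\frac{\gamma\,P(L')\,\psi(L')}{16\,M(L')\,\psi(L)}\le M(L).$$
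Using part 1 and $\psi\ge1$, we obtain
$$\sum M(L')\log\frac{P(L')}{M(L')}\le M(L)\log\frac{32}\gamma+M(L)\log\psi(L)-\sum M(L')\log\psi(L').$$

The terms containing $\psi$ telescope when we sum over $L$. Hence the sum of (11) over all proper descendants is at most
$$M_0\Big(2k+k\log\frac{32}\gamma+\log\Phi+\gamma(3\Lambda+1)\Big)=O(\gamma\Lambda)M_0 .$$

Averaging (10) over the $\Lambda$ values of $\sigma$ now gives
$$\frac1\Lambda\sum_\sigma\sum_LG_\sigma(L)\ge(1-O(\gamma))M_0-2^{2\Lambda}.$$
This inequality holds trivially when $M_0<1$.

There are at most $1+\|\xi\|/2^{3\Lambda}$ root runs, and their total mass is at least $(1-O(\gamma))\|\xi\|$. By (9),
$$\sum_{t\in I}\min\{Sy(t),Sy'(t)\}\ge(1-O(\gamma))\|\xi\|-2^{2\Lambda}.$$
This proves (b) with $R=2^{2\Lambda}$, and completes the proofs of Theorems 5 and 2. ∎

## 5. What remains open

We do not determine the constant in the exponent. The lower bound suggests that the exact answer may be $\Theta(2^{\log^* n})$.

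Theorem 2 is sequential and assumes a known density bound. The algorithm of [4] is parallel, adapts to the current graph, and also certifies that subgraphs are dense. Theorem 1 applies to its orientation, but whether its core-number and density estimates can be maintained in $2^{O(\log^* n)}$ amortized time remains open.

## References

1. G. S. Brodal and R. Fagerberg. Dynamic representations of sparse graphs. WADS 1999.
2. Ł. Kowalik. Adjacency queries in dynamic sparse graphs. *Information Processing Letters*, 2007.
3. M. He, G. Tang and N. Zeh. Orienting dynamic graphs, with applications to maximal matchings and adjacency queries. ISAAC 2014.
4. Q. De Man, L. Dhulipala, K. N. Gowda and Z. Wang. Batch-dynamic coreness and applications with logarithmic work via balanced pressures. arXiv:2611.24905, 2026.
5. S. Hiken and N. Wein. Dynamic edge orientation on low-arboricity graphs: breaking the $\log n$ barrier. arXiv:2611.10161, 2026.
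6. Dynamic graph orientation in $O(\log\log n)$ amortized time. arXiv:2612.09982, 2026.
7. Dynamic edge orientation in iterated logarithmic time. arXiv:2612.13679, 2026.
8. O. Neiman and S. Solomon. Simple deterministic algorithms for fully dynamic maximal matching. STOC 2013.
9. G. Arzhantseva, E. Guentner and J. Špakula. Coarse non-amenability and coarse embeddings. *Geometric and Functional Analysis*, 2012.
10. H. Kaplan and S. Solomon. Dynamic representations of sparse distributed networks: a locality-sensitive approach. SPAA 2018.
11. R. Cole and U. Vishkin. Deterministic coin tossing with applications to optimal parallel list ranking. *Information and Control*, 1986.
12. D. D. Sleator and R. E. Tarjan. A data structure for dynamic trees. *Journal of Computer and System Sciences*, 1983.
13. M. A. Bender and M. Farach-Colton. The level ancestor problem simplified. *Theoretical Computer Science*, 2004.
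14. S. Sawlani and J. Wang. Near-optimal fully dynamic densest subgraph. STOC 2020.
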